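\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\begin{center}
\Large\textbf{GLOBAL WEAK SOLUTIONS FOR AN INEXTENSIBLE VESICLE IN A THREE-DIMENSIONAL STOKES FLUID}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study a closed fluid membrane of sphere type which is locally inextensible, carries the Canham--Helfrich bending energy and moves in a three-dimensional Stokes fluid. We prove that weak solutions exist for all times whenever the initial energy lies below an explicit threshold. Without spontaneous curvature this threshold is the Li--Yau bound $8\pi$. No symmetry and no closeness to an equilibrium are assumed. The membrane stays embedded, the balance of forces holds without defect measures, and an equilibrium is approached along a sequence of times. Inextensibility makes the test functions depend on the unknown membrane. We treat this by a hybrid approximation: the test space is updated only at discrete times, while the membrane is determined at all times by a variational problem which retains the energy inequality.
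\end{abstract}

\section{Introduction}

This article proves the global existence of weak solutions to the equations of motion of a vesicle. A vesicle is a closed lipid membrane, filled with a viscous fluid and surrounded by another one. The membrane is itself a two-dimensional incompressible fluid, and it resists bending according to the energy of Canham \cite{canham} and Helfrich \cite{helfrich}. The problem therefore belongs both to \emph{fluid-structure interaction} and to the theory of \emph{geometric flows}. Vesicles serve as models for red blood cells and as drug carriers. At their scale inertia is negligible, and the Stokes model considered here is the usual one in physics and numerical analysis, see \cite{kraus,veerapaneni}.

The existence theory for sharp membranes is local or perturbative. For the Stokes model with an additional surface viscosity, K\"ohne and Lengeler \cite{koehne} proved local well-posedness, and Lengeler \cite{lengeler} obtained global solutions near local minimizers of the energy. These are the results closest to ours. Short-time results for related models with inertia are given in \cite{cheng,wang}, and the planar problem is treated in \cite{garcia}. Weak solutions for large data are known when the membrane is replaced by a phase field \cite{du}, and, up to self-contact or degeneration, for shells which move in a prescribed direction or carry a regularized energy \cite{lengelerruzicka,muha,kampschulte}. To our knowledge, global existence for the three-dimensional vesicle equations away from equilibrium has remained open.

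More is known without the fluid. Kuwert and Sch\"atzle \cite{kuwertschaetzle} showed that the Willmore flow of spheres is global below the energy $8\pi$. For flows with prescribed area and volume see \cite{rupp}, and for minimizing movements of varifolds see \cite{brazda}. Energy minimizers were constructed in \cite{schygulla,mondino}. We obtain global weak solutions of the hydrodynamic problem under the same energy bound as in \cite{kuwertschaetzle}, see Theorem \ref{main}. The $L^2$-estimates for the bending force which underlie the theory of the Willmore flow are not available here, since the viscous dissipation controls this force only in a negative Sobolev space.

The first difficulty is that the test functions must have zero surface divergence on the unknown membrane. Scherz \cite{scherz}, building on \cite{bnss}, met an analogous problem for insulating bodies in a conducting fluid, where the test functions are curl-free in the unknown solid. His remedy is a hybrid approximation. The geometry which defines the test space is evaluated only at discrete times, other unknowns depend on the time inside each interval, and the coupling is arranged so that an energy inequality survives. We take over the freezing of the test space and obtain the energy inequality by De Giorgi's variational interpolation \cite{ags}.

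The second difficulty has no counterpart for rigid bodies. The bending force is quadratic in the curvature, which the energy bounds only in $L^2$. Compactness has to come from the equation, so the approximate membrane must solve an exact elliptic equation, although it is driven by a velocity adapted to an earlier membrane. We achieve this by relaxing the transport equation. We then compare the two membranes in conformal parametrizations and bound the full bending force in $H^{-1/2}$ by the dissipation. This estimate and the resulting limit passage are the new parts of the proof.

Sections \ref{model}--\ref{membrane} describe the model, and Section \ref{weak} contains the main result. The approximate system is introduced in Section \ref{approx} and solved in Section \ref{existence}. The limit passages occupy Sections \ref{force}--\ref{time}. The geometric and functional analytic lemmas are proved in the Appendix.

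\subsection{Model}\label{model}

At time $t\ge0$ the membrane is a surface $\Sigma(t)\subset\R^3$ of sphere type. We denote by $n$ its outer unit normal, by $\mathbb A$ its second fundamental form and by $H=\dv_\Sigma n$ its mean curvature. The other unknowns are the velocity $u$ and the pressure $p$ of the fluid, and the tension $\gamma$ of the membrane. The only initial condition is $\Sigma(0)=\Sigma_0$.

\subsection{Fluid subsystem}

The viscosity $\nu_\Sigma$ equals $\nu_->0$ inside and $\nu_+>0$ outside of the membrane. The velocity is continuous, vanishes at infinity and satisfies
\begin{equation}\label{stokes}
\dv\mathbb T=0,\quad \dv u=0\quad\text{in }\R^3\setminus\Sigma(t),\qquad \mathbb T=2\nu_\Sigma\mathbb D(u)-p\,\mathrm{Id},
\end{equation}
where $\mathbb D(u)$ is the symmetric gradient.

\subsection{Membrane subsystem}\label{membrane}

Let $c_0\in\R$ be the spontaneous curvature. The bending energy and the Willmore energy are
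\[
E(\Sigma)=\frac14\int_\Sigma(H-c_0)^2\,dA,\qquad W(\Sigma)=\frac14\int_\Sigma H^2\,dA.
\]
The bending modulus has been absorbed into the unit of time. Denote by $V_n$ the normal velocity of $\Sigma(t)$ and by $[\mathbb T]$ the outer minus the inner value of the stress. On $\Sigma(t)$ we require
\begin{gather}
V_n=u\cdot n,\qquad \dv_\Sigma u=0,\\
[\mathbb T]n+\nabla_\Sigma\gamma-\gamma Hn=\Big(-\tfrac12\Delta_\Sigma H-\tfrac12(H-c_0)|\mathbb A|^2+\tfrac14(H-c_0)^2H\Big)n.\label{balance}
\end{gather}
The right-hand side of \eqref{balance} is the $L^2$-gradient of $E$. The tension is the Lagrange multiplier of the inextensibility condition $\dv_\Sigma u=0$.

\section{Variational formulation and main result}\label{weak}

\subsection{Notation}

Differential operators and function spaces on $\Sp$ refer to the round metric. The symbols $H^{\pm1/2}$ and $H^{3/2}$ denote spaces on $\Sp$, and $\langle\cdot,\cdot\rangle$ is the duality on $\Sp$. The symbols $H^{\pm3}$ denote spaces on $\R^3$.

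A \emph{weak immersion} is a map $f\in W^{2,2}\cap W^{1,\infty}(\Sp;\R^3)$ with $|df(v)|\ge c|v|$ almost everywhere for some $c>0$. For a positively oriented orthonormal frame $e_1,e_2$ we put
\[
N_f=df(e_1)\times df(e_2),\qquad \Area(f)=\int_{\Sp}|N_f|,\qquad \Vol(f)=\frac13\int_{\Sp}f\cdot N_f.
\]
Further, $n=N_f/|N_f|$ and $H=-g^{il}\partial_{il}f\cdot n$, where $g$ is the induced metric.

A \emph{membrane} is the image $\Sigma$ of a weak immersion which is a bi-Lipschitz embedding. It is oriented by the outer normal, and $\chi_\Sigma$ denotes the characteristic function of its interior. For $X\in C^1(\R^3;\R^3)$ we have
\[
\int_{\R^3}\chi_\Sigma\dv X=\int_\Sigma X\cdot n\,dA,\qquad \int_\Sigma\dv_\Sigma X\,dA=\int_\Sigma H\,X\cdot n\,dA.
\]
Hence $\Sigma$, $n$ and $H$ are determined by $\chi_\Sigma$. For smooth $\phi$ we set
\[
\delta E(\Sigma)[\phi]=\frac{d}{ds}\Big|_{s=0}E\big((\mathrm{id}+s\phi)(\Sigma)\big).
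\]

Let $\cV=\{\phi\in L^6(\R^3;\R^3):\nabla\phi\in L^2,\ \dv\phi=0\}$, with the norm $\|\nabla\phi\|_{L^2}$. Smooth compactly supported fields are dense in $\cV$, and elements of $\cV$ have traces in $H^{1/2}(\Sigma)$, see Lemma \ref{trace}. The form
\[
a_\Sigma(u,\phi)=\int_{\R^3}2\nu_\Sigma\,\mathbb D(u):\mathbb D(\phi)
\]
is bounded and coercive on $\cV$, uniformly in $\Sigma$. The test space associated with $\Sigma$ is the closed subspace
\[
T(\Sigma)=\Big\{\phi\in\cV:\ \int_\Sigma\phi\cdot(\nabla_\Sigma\psi-H\psi n)\,dA=0\ \text{ for all Lipschitz }\psi:\Sigma\to\R\Big\}.
\]
The condition in it is the weak form of $\dv_\Sigma\phi=0$.

\subsection{Weak solutions}

\begin{definition}\label{def}
Let $\Sigma_0$ be a membrane with area $A_0$ and enclosed volume $V_0$. A weak solution of \eqref{stokes}--\eqref{balance} consists of membranes $\Sigma(t)$, $t\ge0$, and a field $u\in L^2(0,\infty;\cV)$ with the following properties.
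\begin{itemize}
\item[(i)] Each $\Sigma(t)$ has area $A_0$ and encloses the volume $V_0$. The function $\chi(t)=\chi_{\Sigma(t)}$ belongs to $C([0,\infty);L^1(\R^3))$.
\item[(ii)] For all $t\ge0$ and $\psi\in C_c^\infty(\R^3)$,
\begin{equation}\label{transport}
\int_{\R^3}(\chi(t)-\chi_{\Sigma_0})\psi=\int_0^t\!\int_{\R^3}\chi\,u\cdot\nabla\psi.
\end{equation}
\item[(iii)] For almost all $t$, the functional $\delta E(\Sigma(t))$ extends continuously to $\cV$, $u(t)\in T(\Sigma(t))$, and
\begin{equation}\label{momentum}
a_{\Sigma(t)}(u(t),\phi)+\delta E(\Sigma(t))[\phi]=0\qquad\forall\phi\in T(\Sigma(t)).
\end{equation}
\item[(iv)] For almost all $t$ there is $\gamma(t)\in H^{1/2}(\Sigma(t))$ with
\begin{equation}\label{tension}
a_{\Sigma(t)}(u(t),\phi)+\int_{\Sigma(t)}\gamma(t)\dv_\Sigma\phi\,dA+\delta E(\Sigma(t))[\phi]=0\qquad\forall\phi\in\cV\cap C_c^\infty.
\end{equation}
\end{itemize}
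\end{definition}

By \eqref{momentum}, the velocity at time $t$ is uniquely determined by $\Sigma(t)$. For sufficiently regular solutions, integration by parts in \eqref{transport} and \eqref{tension} gives back \eqref{stokes}--\eqref{balance}.

\subsection{Main result}

\begin{theorem}\label{main}
Let $\nu_\pm>0$ and $c_0\in\R$, and let $\Sigma_0$ be a membrane with
\begin{equation}\label{threshold}
\sqrt{E(\Sigma_0)}+\tfrac12|c_0|\sqrt{A_0}<\sqrt{8\pi}.
\end{equation}
Then there is a weak solution in the sense of Definition \ref{def} which satisfies
\begin{equation}\label{energy}
E(\Sigma(t))+\int_0^ta_{\Sigma(s)}(u(s),u(s))\,ds\le E(\Sigma_0)\qquad\text{for all }t\ge0.
\end{equation}
It has the following further properties.
\begin{itemize}
\item[(a)] The map $t\mapsto\Sigma(t)$ is continuous in the Hausdorff distance. The membranes have conformal parametrizations whose bi-Lipschitz constants are bounded uniformly in $t$.
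\item[(b)] For almost all $t$, $\|\gamma(t)\|_{H^{1/2}(\Sigma(t))}\le C(1+\|u(t)\|_\cV)$, with $C$ independent of $t$.
\item[(c)] There are $t_j\to\infty$ and $z_j\in\R^3$ such that $\Sigma(t_j)-z_j$ converges in the Hausdorff distance to a membrane which is a critical point of $E$ for prescribed area $A_0$ and volume $V_0$.
\end{itemize}
\end{theorem}

For $c_0=0$, condition \eqref{threshold} reads $W(\Sigma_0)<8\pi$. By \cite{schygulla}, such surfaces exist for every isoperimetric ratio, so the theorem covers arbitrarily deflated vesicles. We make no claim about uniqueness or smoothness, about higher energy or genus, or about models with inertia or surface viscosity.

\section{Approximate system}\label{approx}

A round sphere is a stationary solution with $u=0$ and $\gamma=0$. We may therefore assume $36\pi V_0^2<A_0^3$. By \eqref{threshold} we can fix $E_1>E(\Sigma_0)$ and $W_1<8\pi$ with $\sqrt{E_1}+\frac12|c_0|\sqrt{A_0}<\sqrt{W_1}$. For surfaces of area $A_0$ the triangle inequality gives
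\begin{equation}\label{inactive}
E\le E_1\quad\Longrightarrow\quad W<W_1.
\end{equation}
Let $\cS$ be the set of membranes with area $A_0$, volume $V_0$ and $W\le W_1$. Unless stated otherwise, constants $C$ depend only on $A_0,V_0,E_1,W_1,c_0$ and $\nu_\pm$.

A weak immersion is \emph{conformal} if $|df(v)|=e^\lambda|v|$ for some function $\lambda$. In this case $|N_f|=e^{2\lambda}$, and the derivatives of $\Vol$ and $\Area$ at $f$ are $N_f$ and
\[
M_f:=-\Delta f=HN_f.
\]
By Lemma \ref{param} there is a constant $\Lambda$ such that every $\Sigma\in\cS$ has a conformal parametrization with $|\lambda|\le\Lambda$. We denote by $\cC$ the set of all conformal weak immersions with $|\lambda|\le3\Lambda$, area $A_0$, volume $V_0$ and $W\le W_1$. By the same lemma these maps are uniformly bi-Lipschitz. In particular, the membranes in $\cS$ have uniformly bounded diameter.

We fix three parameters $\kappa,\epsilon,\Delta t\in(0,1]$ and set
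\[
E_\kappa(\Sigma)=E(\Sigma)+\kappa\int_\Sigma(H-c_0)^4\,dA.
\]
Let $\Sigma'\in\cS$ satisfy $E_\kappa(\Sigma')\le E_1$, and let $0<\tau\le\Delta t$. A \emph{step of length $\tau$ from $\Sigma'$} is a minimizer $(\Sigma,u,\mu)\in\cS\times T(\Sigma')\times H^3$ of
\begin{equation}\label{functional}
E_\kappa(\Sigma)+\frac\tau2R,\qquad R:=a_{\Sigma'}(u,u)+\epsilon\|\mu\|_{H^3}^2,
\end{equation}
under the constraint
\begin{equation}\label{relaxed}
\int_{\R^3}(\chi_\Sigma-\chi_{\Sigma'})\psi=\tau\int_{\R^3}\chi_{\Sigma'}\,u\cdot\nabla\psi-\tau\epsilon\,(\mu,\psi)_{H^3}\qquad\forall\psi\in H^3.
\end{equation}
Note that \eqref{relaxed} determines $\mu$ from $\Sigma$ and $u$.

The approximate solution starts from some $\Sigma^0\in\cS$ with $E_\kappa(\Sigma^0)\le E_1$. Once $\Sigma^{k-1}$ is known, its value at a time $t\in((k-1)\Delta t,k\Delta t]$ is a step of length $t-(k-1)\Delta t$ from $\Sigma^{k-1}$. We call its value at $k\Delta t$ $(\Sigma^k,u^k,\mu^k)$. On this interval, $\tilde R(t)$ denotes the quantity $R$ at time $t$, and $\bar R(t)$ denotes the quantity $R$ at time $k\Delta t$.

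The $\Delta t$-level freezes the test space as in \cite{scherz}. On each interval the test space is the known linear space $T(\Sigma^{k-1})$. The discrete values alone would give only half of the dissipation in \eqref{energy}. The other half is supplied by the intermediate times.

The $\epsilon$-level lets the membrane deviate from the flow at a high cost. A similar relaxation of the transport equation appears in the model of \cite{abelsroeger}. Here it allows us to vary the membrane freely, so that the whole bending force is identified. The time step will be much smaller than $\epsilon$.

The $\kappa$-level makes the curvature subcritical, in the spirit of \cite{kll}. It is only needed to know that a quantity absorbed in Section \ref{force} is finite.

\section{Existence of the approximate solution}\label{existence}

\subsection{Existence of the membrane and the velocity}

For $\Sigma,\Sigma'\in\cS$ let $w=\chi_\Sigma-\chi_{\Sigma'}$, and let $w_r$ be its mollification at scale $r\le1$. Since the perimeters equal $A_0$,
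\[
\|w\|_{L^1}=\int w(w-w_r)+\int w\,w_r\le Cr+Cr^{-3}\|w\|_{H^{-3}}.
\]
Optimizing in $r$, we obtain
\begin{equation}\label{interpolation}
\|\chi_\Sigma-\chi_{\Sigma'}\|_{L^1}\le C\|\chi_\Sigma-\chi_{\Sigma'}\|_{H^{-3}}^{1/4}.
\end{equation}
Moreover, \eqref{relaxed} implies
\begin{equation}\label{increment}
\|\chi_\Sigma-\chi_{\Sigma'}\|_{H^{-3}}\le C\tau R^{1/2}.
\end{equation}
The triple $(\Sigma',0,0)$ is admissible. So we need only consider competitors for which \eqref{functional} is at most $E_1$, and these satisfy $\|\chi_\Sigma-\chi_{\Sigma'}\|_{L^1}\le C\tau^{1/8}$. From now on we take $\Delta t=\Delta t(\epsilon)\le\epsilon$ so small that this bound is below $V_0$ and below the number $\delta(\epsilon)$ of Lemma \ref{close}(i). Then the interiors of $\Sigma$ and $\Sigma'$ intersect, and the two membranes have parametrizations $f,f'\in\cC$ with
\begin{equation}\label{near}
\|f-f'\|_{H^{3/2}}\le\epsilon.
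\end{equation}

In particular, the membranes of a minimizing sequence stay in a bounded set. By Lemma \ref{compact} they converge along a subsequence to an element of $\cS$, and $E_\kappa$ is lower semicontinuous. The components $u$ and $\mu$ converge weakly, and \eqref{relaxed} is preserved. Hence a step exists. It satisfies $E_\kappa(\Sigma)\le E_\kappa(\Sigma')\le E_1$, so the approximate solution is defined for all times.

\subsection{Euler--Lagrange equations}

Let $f\in\cC$ satisfy $E_\kappa(f)\le E_1$, and put $h=H-c_0$. Since $-\Delta f=HN_f$, we have $f\in W^{2,4}$ and
\begin{equation}\label{w24}
\|\nabla^2f\|_{L^4}\le C(1+\|h\|_{L^4}).
\end{equation}
We cover $\Sp$ by finitely many stereographic charts over the unit disc $D$. In a chart, $\lambda$ and all derivatives refer to the Euclidean metric.

Under the variation $f+sY$ the normal changes tangentially, whereas $\Delta f$ is normal. Therefore
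\[
\delta H=-e^{-2\lambda}n\cdot\Delta Y+2e^{-4\lambda}(n\cdot\partial_{il}f)(\partial_if\cdot\partial_lY),\qquad \delta(dA)=\partial_lf\cdot\partial_lY\,dx.
\]
For $Y$ supported in the chart this gives
\begin{equation}\label{variation}
\delta E_\kappa(f)[Y]=\int_DG\cdot\Delta Y+Q^l\cdot\partial_lY\,dx,
\end{equation}
where
\[
G=-\big(\tfrac12h+4\kappa h^3\big)n,\qquad Q^l=-2e^{-2\lambda}(G\cdot\partial_{il}f)\,\partial_if+\big(\tfrac14h^2+\kappa h^4\big)\partial_lf.
\]
From \eqref{w24}, $\kappa\|h\|_{L^4}^4\le C$ and H\"older's inequality we get
\begin{equation}\label{GQ}
|Q|\le C|G|(1+|\nabla^2f|),\qquad \|G\|_{L^{4/3}}+\|Q\|_{L^1}\le C,\qquad \|G+\tfrac12hn\|_{L^{4/3}}\le C\kappa^{1/4}.
\end{equation}
In particular,
\begin{equation}\label{c2}
|\delta E_\kappa(f)[Y]|\le C\|Y\|_{C^2}.
\end{equation}

For $\kappa=0$, formulas \eqref{variation} and \eqref{c2} hold for every $f\in\cC$, and \eqref{variation} holds for $Y\in W^{2,2}\cap W^{1,\infty}$. Such a $Y$ is the $W^{2,2}$-limit of smooth maps with bounded gradients. Hence, if the distribution $\delta E(f)$ lies in $H^{-1/2}$, dominated convergence gives
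\begin{equation}\label{ambient}
\delta E(\Sigma)[\phi]=\langle\delta E(f),\phi\circ f\rangle
\end{equation}
for smooth $\phi$. By Lemma \ref{trace}, the right-hand side is continuous on $\cV$.

The next proposition is the central estimate. It transfers the bending force of the new membrane to the old one, where the dissipation controls it.

\begin{proposition}\label{key}
Let $(\Sigma,u,\mu)$ be a step from $\Sigma'$, and let $f,f'$ be as in \eqref{near}. There is a field $F'\in L^2(\Sp;\R^3)$, almost everywhere parallel to $N_{f'}$, such that
\begin{gather}
a_{\Sigma'}(u,\phi)+\langle F',\phi\circ f'\rangle=0\qquad\forall\phi\in T(\Sigma'),\label{discrete}\\
\|\delta E_\kappa(f)-F'\|_{H^{-1/2}}\le C\sqrt\epsilon\,(1+\sqrt R),\qquad \|F'\|_{H^{-1/2}}\le C(1+\sqrt R).\label{forcebound}
\end{gather}
\end{proposition}

\begin{proof}
We first vary $f$ in $W^{2,4}$, keeping $u$ fixed and determining $\mu$ from \eqref{relaxed}. By \eqref{inactive} and Lemma \ref{param}, every nearby map with area $A_0$ and volume $V_0$ parametrizes an element of $\cS$. Write $\chi_{f+Y}$ for the winding number of $f+Y$. Then
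\[
\int_{\R^3}(\chi_{f+Y}-\chi_f)\psi=\int_0^1\!\int_{\Sp}\psi(f+sY)\,Y\cdot N_{f+sY}\,ds.
\]
Since $H^3\subset C^1_b$, the map $Y\mapsto\chi_{f+Y}\in H^{-3}$ is differentiable at $0$. The variation of $\mu$ satisfies $\tau\epsilon(\delta\mu,\psi)_{H^3}=-\langle(\psi\circ f)N_f,Y\rangle$. The derivatives $N_f$ and $M_f$ of the two constraints are independent by Lemma \ref{close}(ii). So there are $\alpha,\beta\in\R$ with
\begin{equation}\label{EL}
\delta E_\kappa(f)=(\mu\circ f+\alpha)N_f+\beta M_f.
\end{equation}
Testing with the fields $Y_1,Y_2$ of Lemma \ref{close}(ii) and using \eqref{c2}, we find $|\alpha|+|\beta|\le C(1+\|\mu\|_{H^3})$.

Next we vary $u$ in $T(\Sigma')$, keeping $\Sigma$ fixed. This gives
\[
a_{\Sigma'}(u,\phi)=-\int_{\R^3}\chi_{\Sigma'}\,\phi\cdot\nabla\mu=-\langle(\mu\circ f')N_{f'},\phi\circ f'\rangle.
\]
For $\phi\in T(\Sigma')$, both $N_{f'}$ and $M_{f'}$ annihilate $\phi\circ f'$. Thus \eqref{discrete} holds for
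\[
F':=(\mu\circ f'+\alpha)N_{f'}+\beta M_{f'}.
\]

By \eqref{near},
\[
\|f-f'\|_{L^\infty}+\|N_f-N_{f'}\|_{L^2}+\|M_f-M_{f'}\|_{H^{-1/2}}\le C\epsilon.
\]
Hence $F'$ differs from \eqref{EL} by at most $C\epsilon(1+\|\mu\|_{H^3})$ in $H^{-1/2}$. As $\epsilon\|\mu\|_{H^3}^2\le R$, this is the first bound in \eqref{forcebound}.

For the second bound, decompose an arbitrary $Y\in H^{1/2}$ by Lemma \ref{constraint}(ii), applied to $f'$:
\[
Y=\phi\circ f'+df'(X)+\langle N_{f'},Y\rangle Y_1'+\langle M_{f'},Y\rangle Y_2',\qquad\phi\in T(\Sigma').
\]
By \eqref{discrete}, the first term contributes at most $C\sqrt R\,\|Y\|_{H^{1/2}}$ to $\langle F',Y\rangle$. The second contributes nothing, because $F'$ is normal. Finally, $|\langle F',Y_i'\rangle|\le C(1+\sqrt R)$ by \eqref{c2} and the first bound.
\end{proof}

\subsection{Energy inequality}

Let $m(\tau)$ be the minimum of \eqref{functional}, and let $R(\tau)$ belong to any minimizer $\Sigma_\tau$. In the variables $\tau u$ and $\tau\mu$ the constraint does not depend on $\tau$. Therefore
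\[
m(s)\le E_\kappa(\Sigma_\tau)+\frac{\tau^2}{2s}R(\tau),
\]
with equality for $s=\tau$. So $m$ is non-increasing, and $m'(\tau)=-\frac12R(\tau)$ wherever $m$ is differentiable. In particular $\tilde R$ is measurable. Since $m\le E_\kappa(\Sigma')$, monotonicity gives $m(\Delta t)\le E_\kappa(\Sigma')+\int_0^{\Delta t}m'$. Summing over the intervals, we conclude that
\begin{equation}\label{discreteenergy}
E_\kappa(\Sigma^k)+\frac12\int_0^{k\Delta t}(\bar R+\tilde R)\,dt\le E_\kappa(\Sigma^0)\qquad\forall k\in\mathbb N.
\end{equation}

\section{Limit passage in the bending force}\label{force}

The use of a divergence form of the Willmore operator goes back to Rivi\`ere \cite{riviere}. A related compactness result for Palais--Smale sequences is given in \cite{bernardriviere}. In our situation the proof is elementary.

\begin{proposition}\label{closure}
Let $0<\kappa_j\to0$, and let $f_j\in\cC$ satisfy $E_{\kappa_j}(f_j)\le E_1$. Assume that $f_j\wto f$ in $W^{2,2}$ and $F_j:=\delta E_{\kappa_j}(f_j)\wto F$ in $H^{-1/2}$. Then $\delta E(f)=F$.
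\end{proposition}

\begin{proof}
It suffices to work in one chart and along a subsequence. Let $G_j,Q_j$ belong to $(f_j,\kappa_j)$, and let $G,Q$ belong to $(f,0)$. By \eqref{variation},
\begin{equation}\label{Geq}
\Delta G_j=\partial_lQ_j^l+F_j\qquad\text{in }D.
\end{equation}

\emph{Step 1: $G_j\in L^4_{\rm loc}(D)$ for each $j$.} We use that $\nabla^2f_j\in L^4$ and $F_j\in W^{-1,2}$. Since $Q_j\in L^1$, equation \eqref{Geq} gives $G_j\in L^r_{\rm loc}$ for all $r<2$. With $r=12/7$, the first inequality in \eqref{GQ} gives $Q_j\in L^{6/5}_{\rm loc}$. Hence $G_j\in W^{1,6/5}_{\rm loc}\subset L^3_{\rm loc}$. Then $Q_j\in L^{4/3}_{\rm loc}$, and $G_j\in W^{1,4/3}_{\rm loc}\subset L^4_{\rm loc}$.

\emph{Step 2: a uniform bound outside a finite set.} Let $B\Subset D$ be a disc and $\zeta\in C_c^\infty(B)$. Then
\[
\Delta(\zeta G_j)=\partial_l(\zeta Q_j^l)+\big[\zeta F_j-Q_j^l\partial_l\zeta+2\partial_l(G_j\partial_l\zeta)-G_j\Delta\zeta\big].
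\]
The bracket is bounded in $W^{-1,4/3}(D)$, by \eqref{GQ} and the embedding $L^1\subset W^{-1,4/3}$. The Calder\'on--Zygmund and Sobolev inequalities, together with \eqref{GQ}, yield
\[
\|\zeta G_j\|_{L^4}+\|\nabla(\zeta G_j)\|_{L^{4/3}}\le C_*\big\|1+|\nabla^2f_j|\big\|_{L^2(B)}\|\zeta G_j\|_{L^4}+C_\zeta.
\]
Here $C_*$ is independent of $B$, $\zeta$ and $j$, and $C_\zeta$ is independent of $j$.

We may assume that $(1+|\nabla^2f_j|)^2dx$ converges weakly to a finite measure. Let $Z\subset D$ be the finite set of its atoms of mass at least $(2C_*)^{-2}$. Every point of $D\setminus Z$ lies in a disc $B$ on which the factor in front of $\|\zeta G_j\|_{L^4}$ is at most $\frac12$ for large $j$. By Step 1 this term can be absorbed. Thus $G_j$ is bounded in $W^{1,4/3}_{\rm loc}(D\setminus Z)$, and hence precompact in $L^2_{\rm loc}(D\setminus Z)$.

\emph{Step 3: convergence outside $Z$.} By Lemma \ref{compact}, $\nabla f_j\to\nabla f$ boundedly almost everywhere, and $h_jn_j\wto hn$ in $L^2$. By \eqref{GQ}, $G_j\wto G$ in $L^{4/3}(D)$. So $G_j\to G$ in $L^2_{\rm loc}(D\setminus Z)$.

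The functions $4\kappa_j|h_j|^3\le|G_j|$ tend to $0$ in $L^{4/3}$ and are bounded in $L^4_{\rm loc}(D\setminus Z)$. Hence they tend to $0$ in $L^2_{\rm loc}(D\setminus Z)$. It follows that $h_j\to h$ in $L^2_{\rm loc}(D\setminus Z)$ and $\kappa_jh_j^4\to0$ in $L^1_{\rm loc}(D\setminus Z)$. The formula for $Q_j$ now shows that $Q_j\to Q$ in distributions on $D\setminus Z$.

As $Q_j$ is bounded in $L^1$, it converges in the sense of measures to $Q+\sum_{z\in Z}q_z\delta_z$ for certain constants $q_z=(q_z^1,q_z^2)$. Therefore
\begin{equation}\label{defect}
\langle F,Y\rangle=\delta E(f)[Y]+\sum_{z\in Z}q_z^l\cdot\partial_lY(z)\qquad\forall Y\in C_c^\infty(D;\R^3).
\end{equation}

\emph{Step 4: the defect vanishes.} Fix $z\in Z$ and $Y\in C_c^\infty(D;\R^3)$, and insert $Y_r(x)=rY((x-z)/r)$ into \eqref{defect}. The norms $\|\Delta Y_r\|_{L^2}$ and $\|\nabla Y_r\|_{L^\infty}$ do not depend on $r$, and the supports shrink to $z$. Since $G\in L^2$ and $Q\in L^1$, we get $\delta E(f)[Y_r]\to0$ as $r\to0$. Also $Y_r\to0$ in $W^{1,2}$, so $\langle F,Y_r\rangle\to0$. Thus $q_z^l\cdot\partial_lY(0)=0$ for every $Y$, that is, $q_z=0$.
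\end{proof}

\section{Limit passage in the test space}

We call $\Sigma\in\cS$ \emph{regular} if it has a parametrization $f\in\cC$ for which $\delta E(f)$ lies in $H^{-1/2}$ and annihilates $df(X)$ for all tangent vector fields $X\in H^{1/2}$. For regular $\Sigma$, \eqref{ambient} and the Lax--Milgram lemma give a unique $U(\Sigma)\in T(\Sigma)$ with
\begin{equation}\label{U}
a_\Sigma(U(\Sigma),\phi)+\delta E(\Sigma)[\phi]=0\qquad\forall\phi\in T(\Sigma).
\end{equation}
It does not depend on the parametrization.

\begin{proposition}\label{fixedtime}
Let $(\Sigma_j,u_j,\mu_j)$ be steps from $\Sigma_j'$ with parameters $\kappa_j,\epsilon_j\to0$ and lengths $\tau_j\le\Delta t(\epsilon_j)$. Assume that the numbers $R_j$ are bounded and that $\chi_{\Sigma_j'}\to\chi_\Sigma$ in $L^1$ for some $\Sigma\in\cS$. Then $\Sigma$ is regular, and
\[
u_j\wto U(\Sigma)\quad\text{in }\cV,\qquad a_\Sigma(U(\Sigma),U(\Sigma))\le\liminf_jR_j.
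\]
\end{proposition}

\begin{proof}
Let $f_j,f_j',F_j'$ be as in Proposition \ref{key}. The membranes stay in a bounded set. By Lemma \ref{compact}, \eqref{near} and \eqref{forcebound}, every subsequence has a further one along which
\[
f_j,\ f_j'\wto f\ \text{ in }W^{2,2},\qquad u_j\wto u\ \text{ in }\cV,\qquad \delta E_{\kappa_j}(f_j),\ F_j'\wto F\ \text{ in }H^{-1/2}.
\]
Here $f\in\cC$ parametrizes $\Sigma$. Proposition \ref{closure} gives $F=\delta E(f)$.

For a smooth tangent field $X$ we have $\langle F_j',df_j'(X)\rangle=0$ and $df_j'(X)\to df(X)$ in $H^{1/2}$. Hence $\langle F,df(X)\rangle=0$. This extends to $X\in H^{1/2}$, because $df$ is a multiplier on $H^{1/2}$ by Lemma \ref{constraint}. So $\Sigma$ is regular.

By Lemma \ref{constraint}(iii), $u\in T(\Sigma)$. For $\phi\in T(\Sigma)$ the same lemma provides $\phi_j\in T(\Sigma_j')$ with $\phi_j\to\phi$ in $\cV$ and $\phi_j\circ f_j'\to\phi\circ f$ in $H^{1/2}$. The viscosities $\nu_{\Sigma_j'}$ are bounded and converge to $\nu_\Sigma$ in measure. Testing \eqref{discrete} with $\phi_j$ and passing to the limit, we find $u=U(\Sigma)$. Since the limit is unique, the whole sequence converges. The last assertion follows by weak lower semicontinuity.
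\end{proof}

\section{Limit passage in the time discretization}\label{time}

\subsection{Convergence of the membranes}

Let $f_0\in\cC$ parametrize $\Sigma_0$. Let $f_{0,j}$ be its smooth approximations from the proof of Lemma \ref{param}, and let $Y_1,Y_2$ be the fields of Lemma \ref{close}(ii) for $f_0$. The maps
\[
(s_1,s_2)\mapsto(\Vol,\Area)(f_{0,j}+s_1Y_1+s_2Y_2)
\]
converge in $C^1$ near $0$ to a map with value $(V_0,A_0)$ and derivative $\mathrm{Id}$ at $0$. So they attain $(V_0,A_0)$ at points tending to $0$. This gives smooth membranes $\Sigma^0_j\in\cS$ with $\chi_{\Sigma^0_j}\to\chi_{\Sigma_0}$ in $L^1$ and $E(\Sigma^0_j)\to E(\Sigma_0)$. We choose $\kappa_j\to0$ so fast that $E_{\kappa_j}(\Sigma^0_j)\to E(\Sigma_0)$, and we put $\epsilon_j=1/j$ and $\Delta t_j=\Delta t(\epsilon_j)$.

Consider the corresponding approximate solutions for large $j$. For $t\in((k-1)\Delta t_j,k\Delta t_j]$ we set
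\[
\chi_j(t)=\chi_{\Sigma_j^{k-1}},\qquad u_j(t)=u_j^k,\qquad\mu_j(t)=\mu_j^k,
\]
and we put $\chi_j(0)=\chi_{\Sigma_j^0}$. Summing \eqref{increment} and using \eqref{discreteenergy} and \eqref{interpolation}, we obtain
\[
\|\chi_j(t)-\chi_j(s)\|_{L^1}\le C(|t-s|+\Delta t_j)^{1/8}.
\]
In particular, the interiors at nearby times overlap. So on bounded time intervals the membranes stay in a bounded set. By Lemma \ref{compact} and the Arzel\`a--Ascoli theorem, there are $\Sigma(t)\in\cS$ such that, along a subsequence,
\[
\chi_j(t)\to\chi(t):=\chi_{\Sigma(t)}\quad\text{in }L^1,\ \text{locally uniformly in }t.
\]
The limit is continuous in $t$, and $\Sigma(0)=\Sigma_0$.

\subsection{Momentum equation}

By \eqref{discreteenergy} and Fatou's lemma, $\bar r=\liminf_j\bar R_j$ and $\tilde r=\liminf_j\tilde R_j$ belong to $L^1(0,\infty)$. Fix a time $t$ at which both are finite. The steps which define $\bar R_j(t)$ and $\tilde R_j(t)$ start from the membrane with characteristic function $\chi_j(t)$. We apply Proposition \ref{fixedtime} to each of the two families, along subsequences realizing the lower limits. It follows that $\Sigma(t)$ is regular and that $u(t):=U(\Sigma(t))$ satisfies \eqref{momentum} and
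\begin{equation}\label{slope}
a_{\Sigma(t)}(u(t),u(t))\le\min\{\bar r(t),\tilde r(t)\}.
\end{equation}
Moreover,
\begin{equation}\label{pointwise}
u_j(t)\wto u(t)\ \text{ in }\cV\ \text{ along every subsequence on which }\bar R_j(t)\text{ is bounded.}
\end{equation}
On the set $\{\bar r<K\}$, the value $u(t)$ is thus almost everywhere the weak limit of $u_j(t)$ along the indices with $\bar R_j(t)<K$. Hence $u$ is weakly measurable, and therefore measurable. By \eqref{slope}, $u\in L^2(0,\infty;\cV)$.

\subsection{Transport equation}

Fix $\psi\in C_c^\infty(\R^3)$ and put
\[
b_j(t)=\int_{\R^3}\chi_j\,u_j\cdot\nabla\psi,\qquad b(t)=\int_{\R^3}\chi\,u\cdot\nabla\psi.
\]
We have $|b_j|\le C_\psi\bar R_j^{1/2}$ and $b\in L^2(0,\infty)$. By \eqref{pointwise} and dominated convergence, $(b_j-b)1_{\{\bar R_j\le K\}}\to0$ in $L^1(0,T)$ for all $K,T>0$. The set $\{\bar R_j>K\}$ has measure at most $C/K$, so the integral of $|b_j-b|$ over it is at most $C_\psi K^{-1/2}$. Hence $b_j\to b$ in $L^1(0,T)$. Furthermore,
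\[
\int_0^T\epsilon_j\|\mu_j\|_{H^3}\,dt\le C\sqrt{\epsilon_jT}\to0.
\]
Summing \eqref{relaxed} over the time steps and letting $j\to\infty$, we obtain \eqref{transport}.

\subsection{Energy inequality}

Fix $t>0$, and use \eqref{discreteenergy} at the last discrete time before $t$. The bending energy is lower semicontinuous by Lemma \ref{compact}. With Fatou's lemma we get
\[
E(\Sigma(t))+\frac12\int_0^t(\bar r+\tilde r)\,ds\le E(\Sigma_0).
\]
By \eqref{slope} this implies \eqref{energy}.

\subsection{Proof of the main result}

We have shown properties (i)--(iii) of Definition \ref{def} and the energy inequality. Assertion (a) follows from Lemmas \ref{param} and \ref{close}(i).

To construct the tension, let $\Sigma=\Sigma(t)$ be regular with parametrization $f$, and write $u=u(t)$. The decomposition in Lemma \ref{constraint}(ii), together with \eqref{U} and \eqref{c2}, gives
\[
\|\delta E(f)\|_{H^{-1/2}}\le C(1+\|u\|_\cV).
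\]
The functional $\ell(\phi)=a_\Sigma(u,\phi)+\delta E(\Sigma)[\phi]$ therefore has norm at most $C(1+\|u\|_\cV)$ on $\cV$, and it vanishes on $T(\Sigma)$. With the operators $B_f$ and $P_f$ of Lemma \ref{constraint}, define $\gamma\circ f\in H^{1/2}$ by
\[
\langle g,\gamma\circ f\rangle=-\ell(P_fg)\qquad\forall g\in H^{-1/2}.
\]
For $\phi\in\cV$ we have $\phi-P_fB_f(\phi\circ f)\in T(\Sigma)$. Hence $\ell(\phi)=-\langle B_f(\phi\circ f),\gamma\circ f\rangle$. For smooth $\phi$ this is \eqref{tension}, and (b) follows from the bound on $\ell$.

It remains to prove (c). Since $\bar r\in L^1(0,\infty)$, there are times $t_i\to\infty$ and indices $j_i\to\infty$ with
\[
\bar R_{j_i}(t_i)\to0,\qquad\|\chi_{j_i}(t_i)-\chi(t_i)\|_{L^1}\to0.
\]
Choose $z_i\in\Sigma(t_i)$. By Lemma \ref{compact}, a subsequence of $\Sigma(t_i)-z_i$ converges to some $\Sigma_\infty\in\cS$, both in the Hausdorff distance and in the sense of characteristic functions. A translate of a step is again a step. So Proposition \ref{fixedtime} shows that $\Sigma_\infty$ is regular and $U(\Sigma_\infty)=0$.

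For the corresponding parametrization $f$, the functional $\delta E(f)$ thus annihilates the first two terms in Lemma \ref{constraint}(ii). Hence $\delta E(f)=\alpha N_f+\beta M_f$ for some $\alpha,\beta\in\R$. This is the Euler--Lagrange equation for prescribed volume and area, and Theorem \ref{main} is proved.\hfill$\Box$

\section{Appendix}

We begin with the elementary compactness of conformal maps.

\begin{lemma}\label{compact}
Let $f_j$ be conformal weak immersions with $|\lambda_j|\le L$, bounded Willmore energy and images in a bounded set. Then a subsequence converges weakly in $W^{2,2}$, strongly in $H^{3/2}$ and uniformly to a conformal weak immersion $f$ with $|\lambda|\le L$. Along it, $df_j\to df$ boundedly almost everywhere and $H_j\wto H$ in $L^2$. Area and volume converge, the winding numbers converge in measure, and $W$, $E$ and $E_\kappa$ are lower semicontinuous.
\end{lemma}

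\begin{proof}
The equation $-\Delta f_j=H_jN_{f_j}$ bounds $f_j$ in $W^{2,2}$, which embeds compactly into $H^{3/2}\subset C^0\cap W^{1,4}$. This gives the convergence of $f_j$, $df_j$ and $H_j$, and hence of area and volume. The winding numbers converge pointwise outside the null set $f(\Sp)$. The energies are integrals of convex functions of $H$ against bounded, almost everywhere convergent weights, and are therefore lower semicontinuous.
\end{proof}

The next lemma rests on two published results. A smooth closed immersed surface with $W<8\pi$ is embedded \cite{liyau}. Further, a smooth embedded sphere in $\R^3$ with area $4\pi$ and $\int|\mathbb A^\circ|^2\,dA\le8\pi-\sigma$, $\sigma>0$, has a conformal parametrization over $\Sp$ with $\|\lambda\|_{L^\infty}\le C(\sigma)$. Here $\mathbb A^\circ$ is the trace-free part of $\mathbb A$. This theorem is due to Lamm and Sch\"atzle \cite{lammschaetzle} and extends work of De Lellis and M\"uller \cite{dlm}. For spheres, $\int|\mathbb A^\circ|^2\,dA=2W-8\pi$, so it covers the whole range $W<8\pi$.

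\begin{lemma}\label{param}
(i) There is a constant $\Lambda$ with the following property. For every weak immersion $f$ with area $A_0$, volume $V_0$ and $W\le W_1$, there is a bi-Lipschitz homeomorphism $\Psi$ of $\Sp$ such that $f\circ\Psi$ belongs to $\cC$ and has $|\lambda|\le\Lambda$.

(ii) The maps in $\cC$ are uniformly bi-Lipschitz. In particular, every $f$ as in (i) parametrizes an element of $\cS$.
\end{lemma}

\begin{proof}
(i) Let $f_j$ be mollifications of $f$, as in \cite{kuwertli}. They converge to $f$ in $W^{2,2}$. By Poincar\'e's inequality, the mean oscillation of $df$ on small discs tends to $0$ uniformly. So for large $j$ the maps $f_j$ are immersions whose metrics are comparable to the round one, uniformly in $j$. Their areas, volumes and energies $W$, $E$ converge to those of $f$.

In particular, $W(f_j)\le\frac12(W_1+8\pi)$ for large $j$. The two quoted results give orientation preserving diffeomorphisms $\Psi_j$ such that $f_j\circ\Psi_j$ is conformal with $|\lambda_j|\le\Lambda(A_0,W_1)$. The maps $\Psi_j$ are bi-Lipschitz uniformly in $j$, so a subsequence converges uniformly to a bi-Lipschitz map $\Psi$. Lemma \ref{compact}, applied to $f_j\circ\Psi_j$, gives the claim.

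(ii) We use Simon's monotonicity argument \cite{simon}. Let $f\in\cC$, $z\in\R^3$ and $s>0$, and put $\xi=f-z$. Testing $-\Delta f=HN_f$ with $\xi/\max\{|\xi|,s\}^2$ gives, for almost every $s$,
\[
\frac1{s^2}\int_{|\xi|<s}(2-H\,\xi\cdot n)\,dA=\int_{|\xi|>s}\Big(H\frac{\xi\cdot n}{|\xi|^2}-2\frac{(\xi\cdot n)^2}{|\xi|^4}\Big)dA\le\frac18\int H^2\,dA.
\]
Hence, for every $s$,
\begin{equation}\label{mono}
\theta(s):=\frac1{s^2}\int_{|\xi|<s}dA\le\frac{W_1}4+\frac1{2s^2}\int_{|\xi|<s}|\xi||H|\,dA.
\end{equation}
By the Cauchy--Schwarz inequality this implies $\theta(s)\le C$.

The maps in $\cC$ are uniformly Lipschitz. Suppose that the lower bound fails. Then there are $f_j\in\cC$ and points $x_j\ne y_j$ with $|f_j(x_j)-f_j(y_j)|/d_j\to0$, where $d_j=|x_j-y_j|$. Choose integers $K_j\to\infty$ with
\[
|f_j(x_j)-f_j(y_j)|\le K_j^{-2K_j-2}d_j,
\]
and put $\xi_j=f_j-f_j(x_j)$. For $s=d_jK_j^{-2i}$, $i=1,\dots,K_j$, the intervals $(s/K_j,K_js)$ are disjoint. So one of these scales $s_j$ has the following property. The integral of $|\nabla^2f_j|^2$ over the set of all $x$ for which $|x-x_j|$, $|x-y_j|$ or $|\xi_j(x)|$ lies in $(s_j/K_j,K_js_j)$ is at most $C/K_j$.

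Take $s=s_j$ in \eqref{mono}, and split the last integral at $|\xi_j|=s_j/K_j$. Using $\theta\le C$, we get
\[
\theta_j(s_j)\le\tfrac14W_1+CK_j^{-1/2}.
\]

On the other hand, consider the rescaled maps $s_j^{-1}\xi_j(\exp_{x_j}(s_j\,\cdot))$ and $s_j^{-1}\xi_j(\exp_{y_j}(s_j\,\cdot))$ on $\R^2$. Along a subsequence they converge locally uniformly and in $W^{1,2}_{\rm loc}$. Both limits are conformal, non-degenerate, zero at the origin, and have vanishing Hessian on $\R^2\setminus\{0\}$. So they are linear parametrizations of planes through $0$, and each has area $\pi$ in the unit ball. As $s_j/d_j\to0$, the two contributions come from disjoint parts of $\Sp$. Thus $\liminf\theta_j(s_j)\ge2\pi>\frac14W_1$, a contradiction.
\end{proof}

\begin{lemma}\label{close}
(i) For every $\epsilon>0$ there is $\delta(\epsilon)>0$ such that any $\Sigma,\Sigma'\in\cS$ with $\|\chi_\Sigma-\chi_{\Sigma'}\|_{L^1}\le\delta(\epsilon)$ have parametrizations $f,f'\in\cC$ with $\|f-f'\|_{H^{3/2}}\le\epsilon$.

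(ii) For every $f\in\cC$ there are $Y_1,Y_2\in C^\infty(\Sp;\R^3)$ with
\[
\|Y_i\|_{C^2}\le C,\qquad\langle N_f,Y_i\rangle=\delta_{i1},\qquad\langle M_f,Y_i\rangle=\delta_{i2}.
\]
\end{lemma}

\begin{proof}
(i) Suppose that the claim fails for pairs $\Sigma_j,\Sigma_j'$ with $\|\chi_{\Sigma_j}-\chi_{\Sigma_j'}\|_{L^1}\to0$. Choose parametrizations $f_j,f_j'$ with $|\lambda_j|,|\lambda_j'|\le\Lambda$. After a common translation and along a subsequence, they converge in $H^{3/2}$ to parametrizations $f,f'$ of the same membrane. The map $\Psi=(f')^{-1}\circ f$ is bi-Lipschitz, orientation preserving and conformal almost everywhere. So it is a M\"obius transformation, and its stretch factor lies in $[e^{-2\Lambda},e^{2\Lambda}]$. Then $f_j'\circ\Psi\in\cC$ and $f_j-f_j'\circ\Psi\to0$ in $H^{3/2}$, a contradiction.

(ii) If $N_f$ and $M_f$ were linearly dependent, then $-\Delta f=cN_f$ for a constant $c$. By elliptic regularity $f$ would be a smooth immersion of constant mean curvature, and thus a round sphere by Hopf's theorem. This contradicts $36\pi V_0^2<A_0^3$. So each $f$ has a smooth dual pair $Y_1,Y_2$. For all maps close to $f$ in $H^{3/2}$, a dual pair is given by linear combinations of $Y_1,Y_2$ with bounded coefficients. Since $\cC$ is compact in $H^{3/2}$ modulo translations, the bound is uniform.
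\end{proof}

For traces and extensions we use the following published results.
\begin{itemize}
\item Let $\Sigma\subset\R^3$ be compact and Ahlfors $2$-regular. Then the trace maps $W^{1,2}(\R^3)$ boundedly onto $H^{1/2}(\Sigma)$, defined by the Gagliardo kernel $|x-y|^{-3}$, and it has a bounded linear right inverse \cite{jonssonwallin}. Moreover $\int_\Sigma|w|\,dA\le C\|\nabla w\|_{L^1}$ for compactly supported $w$ \cite{meyersziemer}. The constants are controlled by the Ahlfors constants and the diameter.
\item The two complementary components of a quasim\"obius image of $\Sp$ in $\R^3$, in particular of a bi-Lipschitz image, are $c$-uniform, with $c$ depending only on the distortion \cite{vaisala}. This means that any two points $x,y$ of a component are joined in it by a curve of length at most $c|x-y|$, along which the length to the nearer endpoint is at most $c$ times the distance to the boundary.
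\item On a bounded John domain, the divergence has a bounded linear right inverse from the mean-free functions in $L^2$ to $W_0^{1,2}$. Its norm depends only on the John constant \cite{adm,drs}.
\end{itemize}

\begin{lemma}\label{trace}
Let $f\in\cC$. Then $\|\phi\circ f\|_{H^{1/2}}\le C\|\phi\|_\cV$ for $\phi\in\cV$, and
\begin{equation}\label{tracel2}
\|v\circ f\|_{L^2}^2\le C\|v\|_{L^2(\R^3)}\|\nabla v\|_{L^2(\R^3)}\qquad\forall v\in W^{1,2}(\R^3).
\end{equation}
Conversely, every $Y\in H^{1/2}$ with $\langle N_f,Y\rangle=0$ equals $\phi\circ f$ for some $\phi\in\cV$ which depends linearly on $Y$ and satisfies $\|\phi\|_\cV\le C\|Y\|_{H^{1/2}}$.
\end{lemma}

\begin{proof}
By Lemma \ref{param}, $\Sigma=f(\Sp)$ is uniformly Ahlfors regular, and composition with $f$ identifies $H^{1/2}(\Sigma)$ with $H^{1/2}$. The two trace estimates follow from the first quoted result, the second one with $w=|v|^2$.

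After a translation, $\Sigma\subset B_\rho(0)$ for a fixed $\rho$. The interior $\Omega_-$ of $\Sigma$ is a bounded uniform domain, and hence a John domain. The set $\Omega_+=B_{3\rho}\setminus\overline{\Omega_-}$ is also a John domain with a uniform constant. Indeed, a point of $\Omega_+\cap B_{2\rho}$ can be joined to a very distant point by a uniform curve. Up to its first contact with $\partial B_{2\rho}$, the length of this curve is at most $c$ times the distance to $\Sigma$. The other points of $\Omega_+$ reach $\partial B_{2\rho}$ radially. From there we continue along $\partial B_{2\rho}$ to a fixed centre.

Extend $Y\circ f^{-1}$ to $v\in W_0^{1,2}(B_{3\rho})$. Then $\int_{\Omega_-}\dv v=\langle N_f,Y\rangle=0$, and therefore also $\int_{\Omega_+}\dv v=0$. Solve $\dv w_\pm=\dv v$ with $w_\pm\in W_0^{1,2}(\Omega_\pm)$, and put $\phi=v-w_--w_+$.
\end{proof}

Finally we study the inextensibility condition. For $f\in\cC$ and $Y\in H^{1/2}$, define the distribution $B_fY$ by
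\begin{equation}\label{B}
\langle B_fY,\psi\rangle=-\int_{\Sp}Y\cdot\big(df(\nabla\psi)+\psi\,\Delta f\big).
\end{equation}
Let $\Sigma=f(\Sp)$. For smooth $\phi$ we have $B_f(\phi\circ f)=e^{2\lambda}(\dv_\Sigma\phi)\circ f$. Moreover,
\[
T(\Sigma)=\{\phi\in\cV:B_f(\phi\circ f)=0\},\qquad\langle B_fY,1\rangle=\langle M_f,Y\rangle.
\]

\begin{lemma}\label{constraint}
Let $f\in\cC$. Then $df$ and $e^{-2\lambda}$ are multipliers on $H^{1/2}$, and $B_f$ maps $H^{1/2}$ to $H^{-1/2}$, all with norms at most $C$. Furthermore:
\begin{itemize}
\item[(i)] There is a linear map $P_f:H^{-1/2}\to\cV$ of norm at most $C$ with $B_f((P_fg)\circ f)=g$.
\item[(ii)] Every $Y\in H^{1/2}$ can be written as
\[
Y=\phi\circ f+df(X)+\langle N_f,Y\rangle Y_1+\langle M_f,Y\rangle Y_2,
\]
where $X\in H^{1/2}$ is a tangent vector field, $\phi\in T(\Sigma)$ and $\|\phi\|_\cV\le C\|Y\|_{H^{1/2}}$.
\item[(iii)] Let $f_j\in\cC$, $f_j\wto f$ in $W^{2,2}$, and $\Sigma_j=f_j(\Sp)$. For each $\phi\in T(\Sigma)$ there are $\phi_j\in T(\Sigma_j)$ with $\phi_j\to\phi$ in $\cV$ and $\phi_j\circ f_j\to\phi\circ f$ in $H^{1/2}$. If $u_j\in T(\Sigma_j)$ and $u_j\wto u$ in $\cV$, then $u\in T(\Sigma)$.
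\end{itemize}
\end{lemma}

\begin{proof}
Functions in $W^{1,2}\cap L^\infty$ are multipliers on $L^4$ and on $W^{1,4/3}$. By complex interpolation they are multipliers on $[L^4,W^{1,4/3}]_{1/2}=H^{1/2}$. This applies to $df$ and to $e^{-2\lambda}=2|df|^{-2}$. We have $B_fY=\dv(df^TY)-\Delta f\cdot Y$, and $\Delta f\cdot Y\in L^{4/3}\subset H^{-1/2}$. So $B_f$ is bounded.

For $g\in H^{-1/2}$ with $\langle g,1\rangle=0$ put $X_g=e^{-2\lambda}\nabla\Delta^{-1}g$. Then $\|X_g\|_{H^{1/2}}\le C\|g\|_{H^{-1/2}}$. Since $f$ is conformal and $\Delta f$ is normal,
\[
B_f(df(X_g))=g,\qquad\langle N_f,df(X_g)\rangle=0.
\]

(i) For general $g$, the distribution $g_0=g-\langle g,1\rangle B_fY_2$ has mean zero. The field $\langle g,1\rangle Y_2+df(X_{g_0})$ is annihilated by $N_f$ and is mapped to $g$ by $B_f$. Let $P_fg$ be its extension from Lemma \ref{trace}.

(ii) Put $\tilde Y=Y-\langle N_f,Y\rangle Y_1-\langle M_f,Y\rangle Y_2$. Then $g=B_f\tilde Y$ has mean zero. The field $\tilde Y-df(X_g)$ is annihilated by $N_f$ and by $B_f$. Its extension from Lemma \ref{trace} is the required $\phi$.

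(iii) For smooth $\phi$, the convergence $f_j\to f$ in $W^{1,4}$ gives
\[
\phi\circ f_j\to\phi\circ f\ \text{ in }H^{1/2},\qquad B_{f_j}(\phi\circ f_j)\to B_f(\phi\circ f)\ \text{ in }H^{-1/2}.
\]
By density and the uniform bounds, the same holds for every $\phi\in\cV$. For $\phi\in T(\Sigma)$ we may therefore take $\phi_j=\phi-P_{f_j}B_{f_j}(\phi\circ f_j)$.

If $u_j\wto u$, then \eqref{tracel2}, applied with a cut-off, and Rellich's theorem give $(u_j-u)\circ f_j\to0$ in $L^2$. Hence $u_j\circ f_j\to u\circ f$ in $L^2$, and we can pass to the limit in \eqref{B}.
\end{proof}

\end{document}
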